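\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=24mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\title{A local Johnson--Lindenstrauss lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a finite subset of a Euclidean space. Abraham, Bartal, and Neiman asked whether the Johnson--Lindenstrauss lemma has a local version, in which no distance is expanded, the distances from each point to its $k$ nearest neighbors are approximately preserved, and the dimension depends only on $k$. Schechtman and Shraibman showed that distortion $1+\eps$ is impossible. We prove that constant distortion is possible, in the optimal dimension $O(\log k)$. As applications, we obtain a local version of Bourgain's theorem in dimension $O(\log k)$, and a dimension reduction with distortion $1+\eps$ along bounded-degree graphs whose edges have comparable lengths.
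\end{abstract}

\section{Introduction}

\subsection{State of the art}

Johnson and Lindenstrauss~\cite{JL} proved that any $n$ points in a Euclidean space can be mapped to dimension $O(\eps^{-2}\log n)$ with all distances preserved up to a factor $1+\eps$. Larsen and Nelson~\cite{LN} showed that this dimension is optimal for $\eps\ge n^{-0.49}$. In many applications, however, only the distances between near neighbors matter, and one may hope for a dimension that does not grow with $n$.

Abraham, Bartal, and Neiman~\cite{ABN07} made this precise. Let $k\ge2$, and let $X$ be a finite metric space with more than $k$ points. For $x\in X$, let $N_k(x)$ consist of the $k$ other points closest to $x$, with ties broken arbitrarily. Let $r(x)$ be the distance from $x$ to the farthest of them. A map $f\colon X\to\R^m$ has \emph{$k$-local distortion} at most $D$ if it is $1$-Lipschitz on all of $X$ and
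\[
|f(x)-f(y)|\ge \dist(x,y)/D\qquad\text{for all $x\in X$ and $y\in N_k(x)$.}
\]
They asked for a local analogue of the Johnson--Lindenstrauss lemma. Schechtman and Shraibman~\cite{SS} ruled out the strongest form: for a fixed $k$ and a small fixed $\eps$, some Euclidean sets of $n$ points need dimension $\Omega(\log n)$ for $k$-local distortion $1+\eps$. This leaves the constant-distortion form of the question.

\begin{problem}[Local dimension reduction, see~\cite{ABN07,ABN09}]\label{prob}
Does every finite subset of a Euclidean space admit a map to $\R^{O(\log k)}$ with $k$-local distortion bounded by an absolute constant?
\end{problem}

The vertices of a regular simplex with $k+1$ vertices show that no smaller order of dimension is possible. Embeddings whose distortion grows with $k$ are known, even for arbitrary metrics.

\begin{theorem}[Abraham--Bartal--Neiman~\cite{ABN09}]\label{thm:ABN}
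Every finite metric space admits a map to $\R^{O(\log^2k)}$ with $k$-local distortion $O(\log k)$.
\end{theorem}

The closest earlier work on Euclidean sets is by Bartal, Recht, and Schulman~\cite{BRS}. They achieve dimension $O(\eps^{-2}\log k)$ and distortion $1+\eps$ inside a small core of each neighborhood. For fixed $\eps$, this core has radius of order $r(x)/\log k$, and their bound on the $k$-local distortion is $O(\log k)$. Gottlieb and Krauthgamer~\cite{GK} obtained related results for doubling sets.

\subsection{Main result}

We answer Problem~\ref{prob} affirmatively. The same map is almost isometric on a core whose relative radius is independent of $k$.

\begin{theorem}[Local dimension reduction]\label{thm:main}
There are absolute constants $C,c>0$ with the following property. Let $0<\eps<1$ and $k\ge2$, and let $X$ be a finite subset of a Euclidean space with $|X|>k$. For each $x\in X$, let $N(x)\subseteq X$ be any set of at most $k$ points. Then there is a $1$-Lipschitz map $f\colon X\to\R^m$ with $m\le C\eps^{-2}\log k$ such that
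\begin{enumerate}[(i)]
\item $|f(x)-f(y)|\ge c\sqrt\eps\,\min\{|x-y|,r(x)\}$ whenever $y\in N(x)$;
\item $|f(x)-f(y)|\ge(1-\eps)|x-y|$ whenever $|x-y|\le c\,\eps\, r(x)$.
\end{enumerate}
In particular, with $N(x)=N_k(x)$ and $\eps=1/2$, we obtain a map to $\R^{O(\log k)}$ with $k$-local distortion $O(1)$.
\end{theorem}

Applied to $k$ points together with one very distant point, part (ii) is the Johnson--Lindenstrauss lemma. So the dimension is optimal in both parameters for $\eps\ge k^{-0.49}$. By~\cite{SS}, part (ii) cannot be extended to all $y\in N_k(x)$.

Our method also applies when the distances to be preserved are the edges of a given graph. This variant appears in~\cite{SS} and was recently studied by Jain and Tu~\cite{JT}.

\begin{theorem}\label{thm:graph}
Let $0<\eps<1$ and $\Delta\ge2$. Let $H$ be a graph of maximum degree at most $\Delta$ on a finite subset $X$ of a Euclidean space.
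\begin{enumerate}[(i)]
\item If $X$ consists of unit vectors, then there is $f\colon X\to\R^m$ with $m=O(\eps^{-3}\log\Delta)$ such that $\ip{f(x)}{f(y)}=\ip xy\pm\eps$ whenever $x$ and $y$ are equal or adjacent.
\item If all edges have length in $[1,\Lambda]$, then there is $f\colon X\to\R^m$ with $m=O(\eps^{-4}\Lambda^2\log\Delta)$ such that $|f(x)-f(y)|=(1\pm\eps)|x-y|$ for every edge $xy$.
\end{enumerate}
\end{theorem}

A degree bound alone is not enough in (ii); compare~\cite{JT}. Take $n$ roots at mutual distance $100\log_2n$, and attach to each a balanced binary tree with $n$ leaves and edges of length one. Join every two trees by an edge, using each leaf at most once. Then $\Delta=3$ and $\Lambda=O(\log n)$. Any map as in (ii) with $\eps=1/2$ keeps the distances between roots within a constant factor of each other, so $m=\Omega(\log n)$ by comparing volumes. Thus the dimension must grow at least linearly with $\Lambda$.

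\subsection{Local version of Bourgain's theorem}

Bourgain~\cite{B} proved that every metric on $n$ points embeds into a Euclidean space with distortion $O(\log n)$, and this is tight~\cite{LLR}. Hence the distortion in Theorem~\ref{thm:ABN} cannot be improved. We reduce its dimension by a factor $\log k$, with no assumption on the growth of balls.

\begin{theorem}\label{thm:bourgain}
Every finite metric space $X$ admits a map to $\R^{O(\log k)}$ with $k$-local distortion $O(\log k)$.
\end{theorem}

We will often use two simple facts. The open ball of radius $r(x)$ about $x$ contains at most $k$ points. Also, $r$ is $1$-Lipschitz, since $r(x)$ is the least radius of a closed ball about $x$ containing at least $k+1$ points. In addition, nonzero vectors satisfy
\begin{equation}\label{eq:normalize}
\left|\frac a{|a|}-\frac b{|b|}\right|\le\frac{2|a-b|}{|a|}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:bourgain}]
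The map $g_1$ from Theorem~\ref{thm:ABN} may bring distant points together, so we first add coordinates that prevent this. Define $\phi(x)\in\R^X$ by
\[
\phi_w(x)=k^{u_w(x)}-1,\qquad u_w(x)=\max\{0,\,1-4\dist(x,w)/r(w)\}.
\]
If $\phi_w(x)\ne0$, then $\dist(x,w)<r(w)/4$, and hence $\frac45r(x)<r(w)<\frac43r(x)$. So $\phi(x)$ has at most $k$ nonzero coordinates, and $\phi(x),\phi(y)$ have disjoint supports when $\dist(x,y)\ge r(x)$. Moreover, $|\phi(x)|\ge\phi_x(x)=k-1$. Put $\psi=\phi/|\phi|$.

Let $\lambda=\dist(x,y)\log k/r(x)$. We claim that $|\psi(x)-\psi(y)|\le200\lambda$. We may assume $\lambda<1/100$. Then every $w$ in the support of $\phi(x)$ or $\phi(y)$ has $r(w)\ge r(x)/2$, so
\[
|\phi_w(x)-\phi_w(y)|\le(e^{8\lambda}-1)(\phi_w(x)+1)\le16\lambda(\phi_w(x)+1).
\]
Thus $|\phi(x)-\phi(y)|\le16\lambda(|\phi(x)|+\sqrt{2k})\le48\lambda|\phi(x)|$, and the claim follows from~\eqref{eq:normalize}.

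Consequently $g_2(x)=r(x)\psi(x)/\log k$ is $O(1)$-Lipschitz, and $|g_2(x)-g_2(y)|\ge r(x)/\log k$ when $\dist(x,y)\ge r(x)$. So $g=(g_1,g_2)$ is $O(1)$-Lipschitz and satisfies
\[
|g(x)-g(y)|=\Omega\big(\min\{\dist(x,y),r(x)\}/\log k\big)\qquad\text{for all }x,y.
\]
In particular $g$ is injective, and the $k$-th nearest neighbor of $g(x)$ in $g(X)$ is at distance $\Omega(r(x)/\log k)$. Apply Theorem~\ref{thm:main} to $g(X)$ with $\eps=1/2$ and $N(g(x))=g(N_k(x))$, compose with $g$, and rescale.
\end{proof}

\subsection{Proof strategy}

A Gaussian matrix with $O(\log k)$ rows works well around any given point. Since $X$ is arbitrarily large, it may still fail somewhere, so we use different matrices in different places. In~\cite{BRS}, the set is cut into small clusters with independent matrices, and the Lov\'asz Local Lemma is applied. The factor $\log k$ is the price of the cluster boundaries. We instead allow one matrix to serve a region of unbounded size. Each point $x$ collects a set $S_x$ of $O(\log k)$ matrices, and nearby points must share a constant proportion of theirs.

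To construct these sets, we use a process that resembles the two-layer nibble by which Chakraborti and Tran~\cite{CT}, building on Loh and Sudakov~\cite{LS}, pack independent transversals in graphs of unbounded order. Their process runs in rounds made of many small iterations. It builds a whole batch of objects at once, so that averaging over the batch gives concentration at individual vertices. Its central invariant is that the remaining degree of a vertex falls in step with the resources used. Here a batch is formed by the rows of a matrix, and our invariant is the following.
\begin{itemize}
\item[$\star$] Whenever a point receives a matrix, its remaining weighted degree falls by a constant factor.
\end{itemize}
The weight of a pair halves each time the pair is served, as in the multiplicative weights method~\cite{AHK}.

There are two main differences. First, the iterations in~\cite{CT} rely on the Local Lemma, whereas all of our events depend on the same matrix. We choose a matrix that suits half of the total weight, and then discard pairs until $\star$ holds. An iteration may then help very few points, but it costs the other points nothing. Second, a point can be a near neighbor of arbitrarily many others. The outer layer of rounds deals with such popular points first. The outcome is the following statement. For matrices $G_1,\dots,G_q$ and $\alpha\in\R^q$, write $G(\alpha)=\sum_t\alpha_tG_t$.

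\begin{theorem}\label{thm:nibble}
Let $d\ge2$, $0<\eta\le1$, and $s=28\lceil\log_2d\rceil$. Consider a digraph on a finite set $Z$, with a loop at every vertex and all out-degrees at most $d$. For each $x\in Z$, let $V_x$ be a nonempty set of at most $d$ unit vectors in $\R^n$. Then there are $m\times n$ matrices $G_1,\dots,G_q$ with $m=O(\eta^{-2}\log d)$, and sets $S_x\subseteq[q]$, with the following properties.
\begin{enumerate}[label=\textbf{A\arabic*}]
\item\label{A1} $|S_x|\le s$ for every $x$.
\item\label{A2} $|S_x\cap S_y|\ge s/28$ whenever $x\to y$ and $y\to x$.
\item\label{A3} If $x\to y$, $u\in V_x$, $v\in V_y$, and $\alpha,\beta\in\R^q$ are supported on $S_x,S_y$ respectively, then
\[
\ip{G(\alpha)u}{G(\beta)v}=\ip\alpha\beta\ip uv\pm\eta|\alpha||\beta|.
\]
\end{enumerate}
\end{theorem}

The final embedding has the form $f(x)=G(a_x)\Psi(x)$. The map $\Psi$ folds $X$ so that $|\Psi(x)|$ is proportional to $r(x)$ while short distances are almost unchanged. The coefficient vector $a_x$ is obtained from the sets $S_x$ by Lipschitz extension. Folding maps of this kind are used in~\cite{BRS,GK}, and Kirszbraun's extension theorem is used in~\cite{GK}.

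\medskip
\noindent\textbf{Organization.} Section~\ref{sec:tools} lists the standard results we need. Sections~\ref{sec:frame}--\ref{sec:analysis} set up, describe, and analyze the algorithm behind Theorem~\ref{thm:nibble}. Section~\ref{sec:reduce} derives Theorems~\ref{thm:main} and~\ref{thm:graph}, and Section~\ref{sec:remarks} contains some questions.

\medskip
\noindent\textbf{Notation.} We write $[q]=\{1,\dots,q\}$, and $a=b\pm c$ for $|a-b|\le c$. Logarithms are natural unless a base is shown, and all implicit constants are absolute. The Euclidean norm is $|\cdot|$ and the operator norm is $\|\cdot\|$. An arc from $x$ to $y$ is written $x\to y$. A \emph{clique} in a digraph is a set $B$ with $x\to y$ for all $x,y\in B$.

\section{Probabilistic and geometric tools}\label{sec:tools}

A \emph{Gaussian matrix} is an $m\times n$ matrix with independent $N(0,1/m)$ entries. The second part of the next lemma is the usual chi-squared tail bound applied to $u+v$ and $u-v$.

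\begin{lemma}[See {\cite[Chapter~2]{W}}]\label{lem:gauss}
Let $G$ be a Gaussian matrix and let $u,v\in\R^n$ be unit vectors.
\begin{enumerate}[(i)]
\item For every $z\in\R^m$, we have $\E\exp\ip{Gu}{z}=\exp(|z|^2/(2m))$.
\item For $0<\gamma<1$, we have $\PP\big[|\ip{Gu}{Gv}-\ip uv|>\gamma\big]\le4e^{-\gamma^2m/8}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[See {\cite[Chapter~4]{V}}]\label{lem:net}
There is a set $\mathcal N$ of at most $9^s$ unit vectors in $\R^s$ such that every $s\times s$ matrix $A$ satisfies $\|A\|\le2\max_{\alpha,\beta\in\mathcal N}\alpha^{\mathsf T}A\beta$.
\end{lemma}

\begin{lemma}[Kirszbraun~\cite{K}]\label{lem:kirszbraun}
An $L$-Lipschitz map from a finite subset of a Euclidean space to another Euclidean space extends to an $L$-Lipschitz map on the whole space, with values in the convex hull of the original image.
\end{lemma}

The last condition is obtained by composing an extension with the nearest-point projection onto the convex hull.

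\begin{lemma}[Schoenberg~\cite{S}]\label{lem:schoenberg}
For a finite subset $X$ of a Euclidean space and $\xi\ge0$, the matrix $(e^{-\xi|x-y|^2})_{x,y\in X}$ is positive semidefinite.
\end{lemma}

\section{Frame of the proof}\label{sec:frame}

We begin the proof of Theorem~\ref{thm:nibble}. Put
\[
T=\lceil\log_2d\rceil,\qquad \gamma=\eta/7,\qquad M=\log(9d^5\,648^s),\qquad m=\lceil8M/\gamma^2\rceil.
\]
Then $s=28T$ and $m=O(\eta^{-2}\log d)$. An \emph{edge} is an unordered pair $xy$ with $x\to y$ and $y\to x$. Loops are edges, and they count once in degrees. Each vertex lies in at most $d$ edges.

We first fix the order in which the edges are treated. Let $\pi(x)$ be the sum of $(2d)^{-j}$ over all directed walks that end at $x$, where $j\ge0$ is the length of the walk. The sum converges because there are at most $|Z|d^j$ walks of length $j$. Define
\[
h(x)=\lfloor\log_{2d}\pi(x)\rfloor,\qquad P(x)=\{y:x\to y\}\cup\{y:y\to x\text{ and }h(y)\ge h(x)-1\}.
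\]
The \emph{level} of an edge $xy$ is $\min\{h(x),h(y)\}$.

\begin{observation}\label{obs}
The following hold for every $x\in Z$.
\begin{enumerate}[(i)]
\item Every edge at $x$ has level $h(x)$ or $h(x)-1$.
\item $|P(x)|\le9d^3$.
\end{enumerate}
\end{observation}

\begin{proof}
Splitting walks by their last arc gives $\pi(x)=1+\frac1{2d}\sum_{y\to x}\pi(y)$. So $y\to x$ implies $h(x)\ge h(y)-1$, and using this in both directions proves (i). If $h(y)\ge h(x)-1$, then $\pi(y)>\pi(x)/(2d)^2$. By the same identity, $x$ has at most $(2d)^3$ in-neighbors of this kind, which proves (ii).
\end{proof}

The sets $S_x$ start empty. Iteration $t$ chooses the matrix $G_t$ and adds $t$ to some of these sets. Write $t_1(x)<t_2(x)<\cdots$ for the current elements of $S_x$.

Fix $\mathcal N$ as in Lemma~\ref{lem:net}. A \emph{test} at $x$ is a tuple $(y,u,v,\alpha,\beta)$ with $y\in P(x)$, $u\in V_x$, $v\in V_y$, and $\alpha,\beta\in\mathcal N$. Provided $|S_x|\le s$, its \emph{score} is
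\begin{equation}\label{eq:score}
\sum_{i=1}^{|S_x|}\Big(\gamma m\,\alpha_i\ip{G_{t_i(x)}u}{z_i}-\frac{\gamma^2m}{2}\,\alpha_i^2|z_i|^2\Big),
\qquad\text{where}\quad z_i=\sum_{j:\,t_j(y)<t_i(x)}\beta_jG_{t_j(y)}v .
\end{equation}
Let $\Pi_x$ be the sum of $\exp(\text{score})$ over all tests at $x$. The vector $z_i$ is determined before iteration $t_i(x)$. Hence $\Pi_x$ changes only when $S_x$ grows, and its new value does not depend on which other sets grow in the same iteration.

We will maintain the following properties for every $x$.
\begin{enumerate}[label=\textbf{B\arabic*}]
\item\label{B1} $|S_x|\le s$.
\item\label{B2} $\Pi_x\le9d^5\,81^s\,8^{|S_x|}$.
\item\label{B3} $\ip{G_tu}{G_tv}=\ip uv\pm\gamma$ for all $t\in S_x$, $y\in P(x)$, $u\in V_x$, and $v\in V_y$.
\end{enumerate}
They hold initially, since there are at most $9d^5\,81^s$ tests at $x$ and all scores are zero.

\section{Randomized algorithm}\label{sec:algorithm}

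There is one round for each level, and the levels are treated in decreasing order. Iterations are numbered consecutively across the rounds. During a round, an edge is \emph{live} if it has the current level and has been served fewer than $T$ times. A live edge that has been served $j$ times has weight $2^{-j}$. Let $w(x)$ be the total weight of the live edges at $x$.

As long as there is a live edge, we perform the next iteration $t$ as follows. All weights refer to the start of the iteration.
\begin{enumerate}
\item Let $x$ be an endpoint of a live edge. Call a matrix \emph{acceptable} for $x$ if taking it as $G_t$ and adding $t$ to $S_x$ would preserve \ref{B2} and \ref{B3} for $x$. Sample Gaussian matrices until the live edges for which the sample is acceptable at both ends carry at least half of the total live weight. Let $G_t$ be this sample, and let $F$ be this set of edges.
\item While there is a vertex $x$ whose edges in $F$ have positive total weight less than $w(x)/5$, remove all of these edges from $F$.
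\item \emph{Serve} each edge that remains in $F$. Call the endpoints of these edges \emph{selected}, and add $t$ to $S_x$ for each selected $x$.
\end{enumerate}

\section{Analysis of the algorithm}\label{sec:analysis}

\subsection{Decay of the weighted degrees}

\begin{claim}\label{cl:degree}
Property \ref{B1} always holds, and every endpoint $x$ of a live edge has $|S_x|<s$.
\end{claim}

\begin{proof}
Within a round, $w(x)$ never increases, and it starts at a value at most $d\le2^T$. If $x$ is selected, then by Step~2 the served edges at $x$ have weight at least $w(x)/5$. Each of them loses at least half of its weight. So $w(x)$ is multiplied by at most $9/10$.

Since $(9/10)^{14}<1/4$, after $14T$ selections in one round we have $w(x)<2^{-T}$. Then $x$ has no live edge. By Observation~\ref{obs}(i), the vertex $x$ has live edges in at most two rounds. The claim follows because $s=28T$.
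\end{proof}

In particular, acceptability in Step~1 is well defined.

\subsection{Progress in each iteration}

\begin{claim}\label{cl:progress}
Each sample in Step~1 succeeds with positive probability, and $F$ is nonempty after Step~2.
\end{claim}

\begin{proof}
Fix an endpoint $x$ of a live edge, and suppose that $t$ is added to $S_x$ with a fresh Gaussian matrix $G_t$. Each score~\eqref{eq:score} gains one term. By Lemma~\ref{lem:gauss}(i) with $z=\gamma m\alpha_iz_i$, the exponential of this term has expectation one. By Markov's inequality, $\Pi_x$ grows by a factor larger than $8$ with probability at most $1/8$. By Lemma~\ref{lem:gauss}(ii), property \ref{B3} fails for $x$ with probability at most
\[
9d^5\cdot4e^{-\gamma^2m/8}\le4\cdot648^{-s}\le1/8.
\]
So the matrix is acceptable for $x$ with probability at least $3/4$, and for both ends of a live edge with probability at least $1/2$. If $w_0$ is the total live weight, the expected weight of $F$ is therefore at least $w_0/2$. This proves the first assertion.

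Each vertex causes a removal in Step~2 at most once. The total weight removed is thus at most $\frac15\sum_xw(x)\le\frac25w_0<\frac12w_0$, so some edge remains.
\end{proof}

Every iteration serves an edge, and no edge is served more than $T$ times. Hence the algorithm terminates almost surely, say after $q$ iterations. A selected vertex always receives a matrix that is acceptable for it, so \ref{B1}--\ref{B3} hold at the end.

\subsection{Wrapping up the proof}

Property \ref{A1} is \ref{B1}. Every edge is served exactly $T$ times, which gives \ref{A2}. It remains to prove \ref{A3}.

Let $W$ be the maximum of $|G(\beta)v|^2$ over all $y\in Z$, $v\in V_y$, and unit vectors $\beta$ supported on $S_y$. For $u\in V_x$ and $v\in V_y$, define an $s\times s$ matrix $A(x,y,u,v)$ as follows. Its $(i,j)$ entry is $\ip{G_{t_i(x)}u}{G_{t_j(y)}v}$ if both indices exist and $t_j(y)<t_i(x)$. All other entries are zero.

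\begin{claim}\label{cl:triangular}
If $x\to y$ or $y\to x$, then $\|A(x,y,u,v)\|\le\gamma(W+1)$.
\end{claim}

\begin{proof}
Write $A=A(x,y,u,v)$. We may assume $A\ne0$, so $y$ was selected in some iteration before one in which $x$ was selected. Levels are treated in decreasing order, so Observation~\ref{obs}(i) gives $h(y)\ge h(x)-1$. Hence $y\in P(x)$.

For $\alpha,\beta\in\mathcal N$, the test $(y,u,v,\alpha,\beta)$ has score at most $\log\Pi_x\le M$, by \ref{B1} and \ref{B2}. Since $|z_i|^2\le W$ and $|\alpha|=1$, this gives
\[
\alpha^{\mathsf T}A\beta=\sum_i\alpha_i\ip{G_{t_i(x)}u}{z_i}\le\frac{\gamma W}2+\frac M{\gamma m}\le\frac{\gamma(W+1)}2.
\]
Now apply Lemma~\ref{lem:net}.
\end{proof}

Let $x\to y$, $u\in V_x$, and $v\in V_y$. Property \ref{A3} says that the matrix with entries
\[
\ip{G_tu}{G_{t'}v}-\mathbf 1_{t=t'}\ip uv\qquad(t\in S_x,\ t'\in S_y)
\]
has norm at most $\eta$. Split it into the parts with $t>t'$, with $t<t'$, and with $t=t'$. Up to zero rows and columns, the first two are $A(x,y,u,v)$ and $A(y,x,v,u)^{\mathsf T}$. The third has at most one nonzero entry in each row and column, so its norm is at most $\gamma$ by \ref{B3}. By Claim~\ref{cl:triangular}, the whole matrix has norm at most $\gamma(2W+3)$.

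Applying this bound with $x=y$ and $u=v$ gives $W\le1+\gamma(2W+3)$. As $\gamma\le1/7$, we get $W\le2$. The norm is therefore at most $7\gamma=\eta$, and Theorem~\ref{thm:nibble} is proved.

\section{Reducing the dimension}\label{sec:reduce}

Throughout this section, $\tau=1/100$ and $\eta=\tau\eps/72$.

\subsection{Mixing the matrices}

Fix matrices and sets given by Theorem~\ref{thm:nibble}. Say that $\alpha\in\R^q$ is \emph{$\theta$-covered} by $B\subseteq Z$ if there is a random element $x$ of $B$ such that $\PP[t\in S_x]\ge\theta$ whenever $\alpha_t\ne0$. Say that $u\in\R^n$ is \emph{known} to $B$ if, for every $x\in B$, it is a multiple of a vector in $V_x$.

For unit vectors $\alpha,\beta$ and arbitrary $u,v$, we have the identity
\begin{equation}\label{eq:tensor}
|\alpha\otimes u-\beta\otimes v|^2=|u-v|^2+\ip uv\,|\alpha-\beta|^2.
\end{equation}

\begin{lemma}\label{lem:mix}
The following hold.
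\begin{enumerate}[(i)]
\item Suppose that $x\to y$ for all $x\in B$ and $y\in B'$. Let $\alpha,\beta$ be $\theta$-covered by $B,B'$, and let $u,v$ be known to $B,B'$, respectively. Then
\[
\ip{G(\alpha)u}{G(\beta)v}=\ip\alpha\beta\ip uv\pm\frac\eta\theta|\alpha||\beta||u||v|.
\]
\item Let $\alpha,\beta$ be unit vectors that are $\tau$-covered by a clique $B$. Suppose that $\ip uv\ge0$ and that $v$ and $u-v$ are known to $B$. Then
\[
|G(\alpha)u-G(\beta)v|^2=(1\pm\eps/4)\,|\alpha\otimes u-\beta\otimes v|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x$ be the random element that covers $\alpha$, and put $p_t=\PP[t\in S_x]$. Define $\alpha^x$ by $\alpha^x_t=\alpha_t\mathbf 1_{t\in S_x}/p_t$ on the support of $\alpha$, and by zero elsewhere. Then $\alpha^x$ is supported on $S_x$, and
\[
\E\,\alpha^x=\alpha,\qquad \E|\alpha^x|^2\le|\alpha|^2/\theta.
\]
Define $\beta^y$ in the same way, with $y$ independent of $x$. Apply \ref{A3} to $\alpha^x,\beta^y$, take expectations, and use the Cauchy--Schwarz inequality.

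(ii) Put $Q=|\alpha\otimes u-\beta\otimes v|^2$. Averaging the two covering distributions shows that $\alpha-\beta$ is $\tau/2$-covered by $B$. Write
\[
G(\alpha)u-G(\beta)v=G(\alpha)(u-v)+G(\alpha-\beta)v,
\]
expand the squared norm, and apply (i) to each term. This gives
\[
|G(\alpha)u-G(\beta)v|^2=Q\pm\frac{2\eta}\tau\big(|u-v|+|\alpha-\beta||v|\big)^2.
\]
By~\eqref{eq:tensor}, $|u-v|\le\sqrt Q$. Since $(\alpha-\beta)\otimes v=(\alpha\otimes u-\beta\otimes v)-\alpha\otimes(u-v)$, we also have $|\alpha-\beta||v|\le2\sqrt Q$. So the error is at most $18\eta Q/\tau=\eps Q/4$.
\end{proof}

Next we produce covered unit vectors. Let $b_x=\mathbf 1_{S_x}/\sqrt s\in\R^q$, so that $|b_x|\le1$ by \ref{A1}. For a probability measure $\mu$ on $Z$, define $p(\mu),\tilde p(\mu)\in\R^q$ by
\[
p(\mu)=\sum_x\mu(x)b_x,\qquad \tilde p(\mu)_t=\max\{0,\,p(\mu)_t-2\tau/\sqrt s\}.
\]

\begin{lemma}\label{lem:truncate}
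Suppose that $\mu(B)\ge1-\tau$ for a clique $B$. Then $a(\mu)=\tilde p(\mu)/|\tilde p(\mu)|$ is well defined and is $\tau$-covered by $B$. For any two such measures, possibly with different cliques,
\[
|a(\mu)-a(\mu')|\le\frac2\tau\,|p(\mu)-p(\mu')|.
\]
\end{lemma}

\begin{proof}
Pick $y\in B$. By \ref{A2}, we have $\ip{b_x}{b_y}\ge1/28$ for all $x\in B$. Hence
\[
|\tilde p(\mu)|\ge\ip{\tilde p(\mu)}{b_y}\ge\ip{p(\mu)}{b_y}-2\tau\ge\frac{1-\tau}{28}-2\tau>\tau.
\]
If $\tilde p(\mu)_t\ne0$, then $\mu\{x:t\in S_x\}>2\tau$, so $\mu\{x\in B:t\in S_x\}>\tau$. Thus $\mu$ conditioned on $B$ is a covering distribution. The last assertion follows from~\eqref{eq:normalize}, because the map $p\mapsto\tilde p$ is $1$-Lipschitz.
\end{proof}

\subsection{Nearest neighbors}

Let $X$ be as in Theorem~\ref{thm:main}. The next lemma provides the folding map. Its kernel is a rescaling of the classical positive definite kernel $1/\cosh(\dist)$ on hyperbolic space; see~\cite{FH}.

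\begin{lemma}\label{lem:fold}
For $0<\kappa\le1$, there is a map $\Psi_\kappa\colon X\to\R^{|X|}$ with $|\Psi_\kappa(x)|=\kappa r(x)$ and $\ip{\Psi_\kappa(x)}{\Psi_\kappa(y)}\ge0$ for all $x,y$, such that
\begin{equation}\label{eq:Psi}
\frac{\Sigma\lambda^2}{\Sigma+\lambda^2}\le|\Psi_\kappa(x)-\Psi_\kappa(y)|^2\le(1+2\kappa^2)\lambda^2,
\end{equation}
where $\lambda=|x-y|$ and $\Sigma=\kappa^2(r(x)^2+r(y)^2)$. Moreover, the unit vectors $\Phi(x)=\Psi_1(x)/r(x)$ satisfy
\begin{equation}\label{eq:Phi}
\frac1{\sqrt3}\min\Big\{1,\frac\lambda{r(x)}\Big\}\le|\Phi(x)-\Phi(y)|\le\frac{2\lambda}{r(x)}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\rho_x=\kappa r(x)$. By Lemma~\ref{lem:schoenberg}, the kernel
\[
\frac{2\rho_x^2\rho_y^2}{\rho_x^2+\rho_y^2+|x-y|^2}
=2\int_0^\infty\big(\rho_x^2e^{-\xi\rho_x^2}\big)\big(\rho_y^2e^{-\xi\rho_y^2}\big)e^{-\xi|x-y|^2}\,d\xi
\]
is positive semidefinite. Choose vectors $\Psi_\kappa(x)$ with this Gram matrix. They have the stated norms and nonnegative inner products, and
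\[
|\Psi_\kappa(x)-\Psi_\kappa(y)|^2=\frac{(\rho_x^2-\rho_y^2)^2+\Sigma\lambda^2}{\Sigma+\lambda^2}.
\]
As $r$ is $1$-Lipschitz, $(\rho_x^2-\rho_y^2)^2\le2\kappa^2\lambda^2\Sigma$. This proves~\eqref{eq:Psi}. Similarly,
\[
|\Phi(x)-\Phi(y)|^2=\frac{2(r(x)-r(y))^2+2\lambda^2}{r(x)^2+r(y)^2+\lambda^2}.
\]
The numerator lies between $2\lambda^2$ and $4\lambda^2$. The denominator lies between $r(x)^2$ and $6\max\{r(x),\lambda\}^2$. This proves~\eqref{eq:Phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
\[
\delta=\frac\tau{384},\qquad L=\frac8{\tau\delta},\qquad \kappa=\frac12\sqrt{\frac\eps{2+L^2}},\qquad \Psi=\Psi_\kappa,\qquad\sigma(x,y)=|\Phi(x)-\Phi(y)|.
\]
Note that $\kappa\le1/32$. Call an ordered pair $(x,y)$ \emph{relevant} if $y\in N(x)$ or $|x-y|<r(x)$. Each $x$ is the first entry of at most $2k$ relevant pairs. By~\eqref{eq:Phi}, $\sigma(x,y)\le1/2$ implies $|x-y|<r(x)$. So every such pair is relevant, and for each $x$ there are at most $k$ such points $y$.

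\medskip
\emph{The matrices.} Let $Z$ be a maximal subset of $X$ whose points are at mutual $\sigma$-distance at least $\delta$. For $x\in X$, put $B(x)=\{z\in Z:\sigma(x,z)\le1/8\}$. For every relevant pair $(x,y)$, draw all arcs from $B(x)$ to $B(y)$. The resulting digraph on $Z$ has all loops and has out-degrees at most $2k^3$. Each $B(x)$ is a clique.

Let $V_z$ consist of the unit vectors in the directions $\Psi(x)$ and $\Psi(x)-\Psi(y)$, where $x$ and $y\ne x$ range over the points within $\sigma$-distance $1/2$ of $z$. Then $|V_z|\le k^2$. Apply Theorem~\ref{thm:nibble} with $d=2k^3$. We obtain $m=O(\eps^{-2}\log k)$.

\medskip
\emph{The coefficients.} Since $|b_z-b_{z'}|\le\sqrt2$ and $Z$ is $\delta$-separated, the map $\Phi(z)\mapsto(\delta b_z,\Phi(z))$ is $2$-Lipschitz on $\Phi(Z)$. Extend it by Lemma~\ref{lem:kirszbraun}. For $x\in X$, the value of the extension at $\Phi(x)$ has the form $(\delta p(\mu_x),\bar\Phi_x)$, where $\mu_x$ is a probability measure on $Z$ and $\bar\Phi_x=\sum_z\mu_x(z)\Phi(z)$.

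By maximality, some point of $Z$ is within $\sigma$-distance $\delta$ of $x$. Hence $|\bar\Phi_x-\Phi(x)|\le3\delta$. As $\Phi$ takes values in the unit sphere,
\[
\sum_z\mu_x(z)\,\sigma(x,z)^2=2\ip{\Phi(x)-\bar\Phi_x}{\Phi(x)}\le6\delta.
\]
Markov's inequality gives $\mu_x(B(x))\ge1-384\delta=1-\tau$. By Lemma~\ref{lem:truncate}, the unit vector $a_x=a(\mu_x)$ is $\tau$-covered by $B(x)$. By the same lemma and~\eqref{eq:Phi},
\begin{equation}\label{eq:a}
|a_x-a_y|\le\frac2\tau\cdot\frac2\delta\,\sigma(x,y)\le\frac{L|x-y|}{r(x)}\qquad\text{for all }x,y\in X.
\end{equation}

\medskip
\emph{The embedding.} Define $g(x)=G(a_x)\Psi(x)$. Fix $x\ne y$, let $\lambda$ and $\Sigma$ be as in Lemma~\ref{lem:fold}, and put $Q=|a_x\otimes\Psi(x)-a_y\otimes\Psi(y)|^2$. Using~\eqref{eq:a} in both orders gives
\[
0\le\ip{\Psi(x)}{\Psi(y)}\,|a_x-a_y|^2\le\kappa^2L^2\lambda^2.
\]
Together with~\eqref{eq:tensor},~\eqref{eq:Psi}, and the choice of $\kappa$, this yields
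\begin{equation}\label{eq:Q}
\frac{\Sigma\lambda^2}{\Sigma+\lambda^2}\le Q\le(1+\eps/4)\lambda^2.
\end{equation}
We claim that
\begin{equation}\label{eq:g}
|g(x)-g(y)|^2=(1\pm\eps/4)\,Q\qquad\text{if $(x,y)$ is relevant.}
\end{equation}
If $\sigma(x,y)\le1/8$, then $B(x)\cup B(y)$ is a clique to which $\Psi(y)$ and $\Psi(x)-\Psi(y)$ are known. So Lemma~\ref{lem:mix}(ii) gives~\eqref{eq:g}. If $\sigma(x,y)>1/8$, then $r(x),r(y)<16\lambda$ by~\eqref{eq:Phi}. Hence $\Sigma\le\lambda^2$, and $Q\ge\Sigma/2$ by~\eqref{eq:Q}. Apply Lemma~\ref{lem:mix}(i) to $|g(x)|^2$, $|g(y)|^2$, and $\ip{g(x)}{g(y)}$. The total error in $|g(x)-g(y)|^2$ is at most
\[
\frac\eta\tau\big(|\Psi(x)|+|\Psi(y)|\big)^2\le\frac{2\eta}\tau\,\Sigma\le\frac\eps4\,Q,
\]
which proves~\eqref{eq:g} in this case too.

If $(x,y)$ is not relevant, then $r(x)\le\lambda$ and $r(y)\le2\lambda$. Lemma~\ref{lem:mix}(i) gives $|g|\le2\kappa r$ everywhere, so $|g(x)-g(y)|\le6\kappa\lambda\le\lambda$. Combining this with~\eqref{eq:Q} and~\eqref{eq:g}, we see that $f=g/(1+\eps/4)$ is $1$-Lipschitz.

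Finally, let $(x,y)$ be relevant and put $\rho=\kappa r(x)$. Since $\Sigma\ge\rho^2$, the same two estimates give
\[
|f(x)-f(y)|^2\ge(1-\eps/4)^3\,\frac{\rho^2\lambda^2}{\rho^2+\lambda^2}.
\]
The right side is at least $\frac19\min\{\lambda,\rho\}^2$, which proves (i). Every pair with $\lambda\le\sqrt\eps\,\rho/2$ is relevant, and for such a pair the right side is at least $(1-\eps/4)^4\lambda^2\ge(1-\eps)\lambda^2$. This proves (ii). In both parts we may take $c=1/(6\sqrt{2+L^2})$.
\end{proof}

\subsection{Graphs of bounded degree}

Here the coefficients must vary slowly along edges. We obtain them from shortest vectors in nested convex hulls, a device familiar from proofs of the mean ergodic theorem.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
For (i), put $u_x=x$ and $R=\lceil10^6/\eps\rceil$. For (ii), put $R=\lceil10^7\Lambda^2/\eps^2\rceil$, and use Lemma~\ref{lem:schoenberg} to choose unit vectors $u_x$ with\[
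\ip{u_x}{u_y}=\exp\big(-\eps|x-y|^2/(4\Lambda^2)\big).
\]
Let $B_j(x)$ be the ball of radius $j$ about $x$ in the graph $H$. Draw an arc $x\to y$ whenever $y\in B_{2R+1}(x)$. Let $V_z$ consist of the vectors $u_x$ with $x\in B_{R+1}(z)$ and their normalized differences. Theorem~\ref{thm:nibble} applies with $Z=X$ and $d=\Delta^{2R+4}$, and gives $m=O(\eps^{-2}R\log\Delta)$, as required.

Let $K_j(x)$ be the convex hull of $\{b_z:z\in B_j(x)\}$, and let $v_j(x)$ be its shortest vector. If $v'$ is the shortest vector of a convex set containing $v$, then $|v-v'|^2\le|v|^2-|v'|^2$. For an edge $xy$, we have $K_j(x)\subseteq K_{j+1}(y)\subseteq K_{j+2}(x)$. Therefore
\[
\sum_{j=0}^{R-1}|v_j(x)-v_{j+1}(y)|^2\le\sum_{j=0}^{R-1}\big(|v_j(x)|^2-|v_{j+2}(x)|^2\big)\le2.
\]
The average $\frac1R\sum_{j=0}^{R-1}v_j(x)$ equals $p(\mu_x)$ for some probability measure $\mu_x$ on the clique $B_R(x)$. By the Cauchy--Schwarz inequality,
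\[
|p(\mu_x)-p(\mu_y)|\le\sqrt{\frac2R}+\frac{|v_R(y)-v_0(y)|}R\le\frac3{\sqrt R}.
\]
By Lemma~\ref{lem:truncate}, the unit vector $a_x=a(\mu_x)$ is $\tau$-covered by $B_R(x)$, and $|a_x-a_y|\le600/\sqrt R$ on every edge. Put $g(x)=G(a_x)u_x$. For an edge $xy$, the set $B_R(x)\cup B_R(y)$ is a clique to which $u_x$, $u_y$, and $u_x-u_y$ are known.

In case (i), we have $\ip{a_x}{a_y}\ge1-\eps/2$ for equal or adjacent $x,y$. Lemma~\ref{lem:mix}(i) then shows that $f=g$ works.

In case (ii), fix an edge $xy$ and put $\xi=\eps|x-y|^2/(4\Lambda^2)$. Then $\eps/(4\Lambda^2)\le\xi\le\eps/4$, so
\[
|u_x-u_y|^2=2(1-e^{-\xi})=(1\pm\eps/8)\,2\xi,\qquad |a_x-a_y|^2\le\frac{600^2}R\le\frac\eps8\cdot2\xi.
\]
By~\eqref{eq:tensor} and Lemma~\ref{lem:mix}(ii), we get $|g(x)-g(y)|^2=(1\pm\eps)\,2\xi$. Hence $f=\Lambda\sqrt{2/\eps}\;g$ works.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Consider the infimum of the constants $D$ such that, for every $k$, all finite Euclidean sets admit $k$-local distortion $D$ in a dimension depending only on $k$. It is greater than $1$ by~\cite{SS}, and it is finite by Theorem~\ref{thm:main}. Our upper bound is very large, and it would be interesting to determine the true value.

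We do not know the best dependence on $\eps$ of the radius in Theorem~\ref{thm:main}(ii). In Theorem~\ref{thm:graph}, it is natural to ask whether dimension $O(\eps^{-2}\log\Delta)$ suffices in part (i), and whether the correct dependence on $\Lambda$ in part (ii) is linear or quadratic.

\end{document}
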